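\documentclass[12pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\val}{val}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}

\title{Rational points on two diagonal quadrics in $\PP^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
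\maketitle

\begin{abstract}
We prove the Hasse principle for smooth intersections of two diagonal quadrics in $\PP^5$ over $\QQ$. This was previously known only under conjectures on prime values of polynomials or on Tate--Shafarevich groups, and it is false in $\PP^4$. The proof is a simultaneous $2$-descent on two families of elliptic curves. It uses the theorem of Green, Tao and Ziegler and the recent $2$-converse theorem.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s:intro}

A conjecture going back to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer (see~\cite{CTSS87}) predicts that a smooth intersection of two quadrics in $\PP^n$ over a number field satisfies the Hasse principle as soon as $n \geq 5$. It is now known for $n \geq 6$. In this paper we consider the remaining case $n=5$, and we settle it over $\QQ$ when the two quadrics are diagonal:
\begin{equation}\label{e:main}
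a_1x_1^2 + \dots + a_6x_6^2 = 0, \qquad b_1x_1^2 + \dots + b_6x_6^2 = 0.
\end{equation}
The following is a consequence of our main result, Theorem~\ref{t:main}.

\begin{thm}\label{t:intro}
Let $a_1,\dots,a_6,b_1,\dots,b_6$ be rational numbers such that $a_ib_j - a_jb_i \neq 0$ for $i \neq j$. If the system~\eqref{e:main} has a non-zero solution in $\RR$ and in every $\QQ_p$, then it has a non-zero solution in $\QQ$.
\end{thm}

\begin{rem}
The condition on the coefficients says exactly that~\eqref{e:main} defines a smooth threefold. The theorem thus applies to every smooth $X = \{Q_1 = Q_2 = 0\} \subseteq \PP^5_\QQ$ for which the sextic form $\det(\lambda Q_1 + \mu Q_2)$ splits over $\QQ$. Once $X$ has a rational point it satisfies weak approximation by~\cite[Theorem A]{CTSS87}. We prove nothing here about pencils whose sextic does not split.
\end{rem}

\begin{rem}
The number of variables cannot be lowered. In \S\ref{ss:five} we check that the smooth surface
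\begin{equation}\label{e:example}
s^2 - t^2 - x^2 + 409y^2 = 0, \qquad 18s^2 - 2t^2 - x^2 + 409z^2 = 0
\end{equation}
has points everywhere locally but no rational point. It is a diagonal variant of the example of Birch and Swinnerton-Dyer~\cite{BSD75}.
\end{rem}

Pairs of diagonal quadratic forms in nine variables were treated by Cook~\cite{Co71} with the circle method. For arbitrary smooth intersections of two quadrics in $\PP^n$ over a number field, the Hasse principle is due to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer~\cite{CTSS87} for $n \geq 8$, to Heath-Brown~\cite{HB18} for $n=7$, and to Wei~\cite{Wei26} for $n = 6$. Wei also deals with singular intersections in $\PP^5$. For smooth intersections in $\PP^5$, the unconditional results known to us require special geometry, such as a conic or a pair of conjugate skew lines. A general diagonal intersection has neither.

Beyond such cases, progress has come from Swinnerton-Dyer's \textbf{descent-fibration method}. One sweeps out the variety by curves of genus $1$ and looks for a locally soluble member whose Jacobian has a very small Selmer group. The method was introduced for diagonal intersections of two quadrics in~\cite{SD95} and developed in~\cite{CTSSD98}. With it Wittenberg~\cite{Wit07} proved the full conjecture for $n \geq 5$, assuming Schinzel's hypothesis and the finiteness of the Tate--Shafarevich groups of elliptic curves. Morgan and Skorobogatov~\cite{MS24} removed Schinzel's hypothesis, at the price of assuming finiteness for Jacobians of curves of genus $2$.

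The \textbf{$2$-converse theorem} recently obtained by OpenAI~\cite{OA26a,OA26b} gives the finiteness of the Tate--Shafarevich group for elliptic curves over $\QQ$ of $2^\infty$-Selmer corank at most $1$. Colliot-Th\'el\`ene and Skorobogatov~\cite{CTS26} have drawn consequences of it for the Hasse principle. It supplies neither Schinzel's hypothesis nor finiteness in genus $2$, and so does not by itself make either of the two theorems above unconditional. What is needed is a descent which involves only elliptic curves over $\QQ$ and only prime values of linear forms. We construct one for~\eqref{e:main}. The $2$-converse theorem, which is at present available in preprint form, enters once, in Corollary~\ref{c:soluble}.

We divide the six variables into two groups of three, so that~\eqref{e:main} becomes an equality $\varphi_1(x) = \varphi_2(x')$ between two quadratic maps $\QQ^3 \to \QQ^2$. Each equation $\varphi_j(x) = w$ is then a $2$-covering of an elliptic curve with rational $2$-torsion. Two features of this family make the argument work. The class of the covering does not depend on the vector $w$, and the discriminant of the elliptic curve is a product of rational linear forms in $w$. The theorem of Green, Tao and Ziegler lets us give prime values to all six linear forms, and a final quadratic twist fixes both root numbers.

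Several ingredients are taken from earlier work. Splitting a diagonal equation into two curves with a common parameter is the strategy of~\cite{SD01} for cubic surfaces. Simultaneous twisting of two $2$-coverings appears in~\cite{SSD05} and~\cite{HS16}. Additive combinatorics was brought into the fibration method in~\cite{BMS14} and~\cite{HSW14}. Harpaz~\cite{Ha19} combined it with $2$-descent on tori, and handled the Legendre symbols which it leaves undetermined by passing to Selmer groups that depend only on finitely many local points. We use a device of the same kind. For elliptic curves, additive combinatorics and $2$-descent were combined by Koymans and Pagano~\cite{KP24}. Our comparison of Selmer groups is a form of the argument of Mazur and Rubin~\cite{MR10}.

In \S\ref{s:descent} we carry out the $2$-descent for a single group of three variables. In \S\ref{s:main} we apply it to any number of groups at once.

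\section{$2$-Descent for pairs of diagonal ternary forms}\label{s:descent}

This section provides a criterion, Corollary~\ref{c:soluble}, for a given class in the $2$-Selmer group to come from a rational point. Throughout the paper the index $r \in \{1,2,3\}$ is read modulo $3$.

\subsection{Preliminaries}

Let $K$ be a field of characteristic $0$ and put
$$ H(K) = \{\beta = (\beta_1,\beta_2,\beta_3) \in (K^*/K^{*2})^3 \;|\; \beta_1\beta_2\beta_3 = 1\}. $$
By a \textbf{parameter} over $K$ we will mean a triple $u = (u_1,u_2,u_3) \in (K^*)^3$ with $u_1+u_2+u_3 = 0$. To a parameter we attach the elliptic curve
$$ E_u:\; y^2 = (x-e_1)(x-e_2)(x-e_3), \qquad (e_1,e_2,e_3) = (0,u_3,-u_2). $$
Thus $u_r = e_{r+2} - e_{r+1}$ for every $r$, and the discriminant is $16(u_1u_2u_3)^2$. For $d \in K^*$ the curve $E_{du}$ is the quadratic twist of $E_u$ by $d$.

The Kummer map $\delta: E_u(K) \to H(K)$ is a homomorphism with kernel $2E_u(K)$. It sends $(x,y)$ to $(x-e_1,x-e_2,x-e_3)$, where a vanishing entry is replaced by the product of the other two (see~\cite[Proposition X.1.4]{Sil09}). On the points $P_r = (e_r,0)$ it takes the values
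\begin{equation}\label{e:torsion}
\begin{gathered}
\delta(P_1) = (-u_2u_3,-u_3,u_2), \qquad \delta(P_2) = (u_3,-u_1u_3,-u_1), \\
\delta(P_3) = (-u_2,u_1,-u_1u_2).
\end{gathered}
\end{equation}

Now let $c_1,c_2,c_3 \in \QQ^2$ be pairwise linearly independent, and consider the quadratic map
$$ \varphi(x_1,x_2,x_3) = x_1^2c_1 + x_2^2c_2 + x_3^2c_3. $$
We attach to it the following constants and linear forms:
\begin{equation}\label{e:data}
\Delta_r = \det(c_{r+1},c_{r+2}), \qquad m_r = \Delta_{r+1}\Delta_{r+2}, \qquad u_r(w) = \Delta_r\det(c_r,w).
\end{equation}
Since $m_1m_2m_3 = (\Delta_1\Delta_2\Delta_3)^2$, the triple $\alpha = (m_1,m_2,m_3)$ defines an element of $H(\QQ)$. We have
$$ u_r(c_r) = 0, \qquad u_r(c_{r+1}) = m_{r+1}, \qquad u_r(c_{r+2}) = -m_{r+2}. $$
Hence the linear form $u_1+u_2+u_3$ vanishes identically. Moreover, as $u_1$ and $u_2$ are independent, the equation $\varphi(x) = w$ is equivalent to
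\begin{equation}\label{e:covering}
u_r(w) = m_{r+1}x_{r+1}^2 - m_{r+2}x_{r+2}^2 \qquad (r=1,2,3).
\end{equation}

\begin{lem}\label{l:values}
Let $w \in K^2$ be such that $u_r(w) \neq 0$ for every $r$, and assume that $E_{u(w)}(K)$ is infinite. Then $w \in \varphi(K^3)$ if and only if $\alpha \in \delta(E_{u(w)}(K))$.
\end{lem}
\begin{proof}
The equations~\eqref{e:covering} say that $e_r + m_rx_r^2$ is independent of $r$. If they hold and $\xi$ is the common value, then at most one $x_r$ vanishes, and $(\xi,\Delta_1\Delta_2\Delta_3x_1x_2x_3)$ is a point of $E_{u(w)}$ which $\delta$ sends to $\alpha$. Conversely, if $\alpha$ is in the image of $\delta$ then its preimage is infinite, and so contains a point $(\xi,\eta)$ with $\eta \neq 0$. We can then write $\xi - e_r = m_rx_r^2$ with $x_r \in K^*$, which gives~\eqref{e:covering}.
\end{proof}

The infiniteness assumption is automatic when $K$ is a completion of $\QQ$.

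\subsection{The local conditions}

Let $v$ be a place of $\QQ$. For a parameter $u$ over $\QQ_v$ we set
$$ W_v(u) = \delta(E_u(\QQ_v)) \subseteq H(\QQ_v). $$
This group has order $2$ if $v = \infty$, order $8$ if $v=2$, and order $4$ otherwise. We write the Hilbert symbol $(\cdot,\cdot)_v$ additively, with values in $\ZZ/2$, and we define a pairing on $H(\QQ_v)$ by
$$ \langle\beta,\gamma\rangle_v = \sum_{r} (\beta_r,\gamma_r)_v. $$
The next two lemmas are standard, and we include the short proofs.

\begin{lem}\label{l:local}\
\begin{enumerate}[(1)]
\item
The group $W_v(u)$ is a locally constant function of $u$, and it does not change when $u$ is multiplied by a square. The group $W_\infty(u)$ depends only on the signs of the $u_r$.
\item
The pairing $\langle\cdot,\cdot\rangle_v$ vanishes on $W_v(u)$.
\end{enumerate}
\end{lem}
\begin{proof}
Each $\beta \in W_v(u)$ has infinitely many preimages, so there are infinitely many $\xi \in \QQ_v$ such that $\xi - e_r$ is non-zero and of class $\beta_r$ for all $r$. For a fixed $\xi$ this is an open condition on $u$. Hence $W_v(u) \subseteq W_v(u')$ for $u'$ close to $u$, and equality holds because the orders agree. The real parameters with given signs form a connected set, which gives the claim for $v = \infty$. The isomorphism $(x,y) \mapsto (\rho^2x,\rho^3y)$ from $E_u$ to $E_{\rho^2u}$ commutes with $\delta$. This proves (1).

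For (2), represent $\beta,\gamma \in W_v(u)$ by $f_r = \xi - e_r$ and $g_r = \xi' - e_r$, with $h = \xi - \xi' \neq 0$. Since $f_r/h - g_r/h = 1$ we have $(f_r/h,-g_r/h)_v = 0$. Expanding, we get
$$ (f_r,g_r)_v = (f_r,-1)_v + (h,f_rg_r)_v. $$
The sum over $r$ vanishes because $f_1f_2f_3$ and $g_1g_2g_3$ are squares.
\end{proof}

For an odd prime $p$ let $H_p^{\un} \subseteq H(\QQ_p)$ be the subgroup of triples whose entries have even valuation. It has order $4$, and the pairing vanishes on it.

\begin{lem}\label{l:types}
Let $p \geq 5$ be a prime and let $u$ be a parameter over $\QQ_p$.
\begin{enumerate}[(1)]
\item
If all three $u_r$ are units, then $E_u$ has good reduction and $W_p(u) = H_p^{\un}$.
\item
If $\val_p(u_r) = 1$ and the other two entries are units, then $E_u$ has multiplicative reduction, $\val_p(\beta_r)$ is even for every $\beta \in W_p(u)$, and
$$ W_p(u) \cap H_p^{\un} = \{\beta \in H_p^{\un} \;|\; \beta_r = 1\}. $$
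\item
If all three $u_r$ have valuation $1$, then $\delta$ maps $E_u[2]$ isomorphically onto $W_p(u)$.
\end{enumerate}
\end{lem}
\begin{proof}
In case (1) the $e_r$ are integral and distinct modulo $p$. If $\xi$ is integral then at most one $\xi - e_r$ is a non-unit, and otherwise the three have the same valuation. So if their product is a non-zero square, all three valuations are even. Thus $W_p(u) \subseteq H_p^{\un}$, and both groups have order $4$.

In case (2) exactly two of the $e_r$ agree modulo $p$, so the reduction is multiplicative. By cyclic symmetry we may take $r=1$. Let $\nu$ be a non-square unit. The affine conic $a^2 - \nu b^2 = u_3$ has $p+1$ points over $\FF_p$, of which at most $4$ satisfy $ab = 0$. Choose a point with $ab \neq 0$, lift $a$ to $\ZZ_p$, and put $\xi = e_1 + a^2$. Both $\xi - e_2$ and $\xi - e_3$ reduce to $\nu b^2$, so $(1,\nu,\nu) \in W_p(u)$. By~\eqref{e:torsion} the entries of $\delta(P_2)$ have valuations $(0,1,1)$. These two classes therefore generate the group $W_p(u)$ of order $4$, and the assertions follow.

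In case (3) the classes~\eqref{e:torsion} have valuations $(0,1,1)$, $(1,0,1)$ and $(1,1,0)$ modulo $2$. Hence $\delta$ is injective on $E_u[2]$, and we conclude by counting.
\end{proof}

\subsection{Partial Selmer groups}

Let $T$ be a finite set of places containing $\infty$, $2$ and $3$. We denote by $\ZZ_T$ the ring of $T$-integers, and by $H_T \subseteq H(\QQ)$ the finite group of triples whose entries have even valuation outside $T$. Such entries can be represented by $T$-units.

\begin{define}
Let $\uu = (u_v)_{v \in T}$, where $u_v$ is a parameter over $\QQ_v$. The \textbf{partial Selmer group} of $\uu$ is
$$ \Sel(\uu) = \{\beta \in H_T \;|\; \beta \in W_v(u_v) \text{ for every } v \in T\}. $$
\end{define}

No global curve is involved in this definition. We may therefore add places to $T$ and choose the new local parameters freely.

\begin{prop}\label{p:compare}
Let $p \notin T$ be a prime, and let $\uu'$ be obtained from $\uu$ by adjoining a parameter $u_p$ over $\QQ_p$.
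\begin{enumerate}[(1)]
\item
If the three entries of $u_p$ are units, then $\Sel(\uu') = \Sel(\uu)$.
\item
Suppose that the $r$-th entry of $u_p$ has valuation $1$ and the other two are units. If some $\beta \in \Sel(\uu)$ is such that $\beta_r$ is not a square in $\QQ_p$, then $\Sel(\uu') \subsetneq \Sel(\uu)$.
\end{enumerate}
\end{prop}
\begin{proof}
Claim (1) follows from Lemma~\ref{l:types}(1). For (2) we may take $r=1$. Let $\gamma \in \Sel(\uu')$. The pairing $\langle\beta,\gamma\rangle_v$ vanishes for $v \in T$ by Lemma~\ref{l:local}(2). It vanishes for $v \notin T \cup \{p\}$ because both classes lie in $H_v^{\un}$. By Hilbert reciprocity $\langle\beta,\gamma\rangle_p = 0$.

By Lemma~\ref{l:types}(2) the valuations of $\gamma$ at $p$ are $(0,n,n)$ modulo $2$, for some $n \in \ZZ/2$. Since $\beta \in H_p^{\un}$ we obtain
$$ 0 = \langle\beta,\gamma\rangle_p = n(\beta_2,p)_p + n(\beta_3,p)_p = n(\beta_1,p)_p = n. $$
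Thus $\gamma \in H_T$, and so $\gamma \in \Sel(\uu)$. The inclusion is strict because $\beta \notin W_p(u_p)$, again by Lemma~\ref{l:types}(2).
\end{proof}

\subsection{Back to rational points}

For an elliptic curve $E$ over $\QQ$ we denote by $\varepsilon(E)$ its root number and by $c(E)$ the $\ZZ_2$-corank of its $2^\infty$-Selmer group. We will need the following two results.

\begin{thm}[Cassels~\cite{Ca62}, Monsky~\cite{Mo96}]\label{t:parity}
The integer
$$ \dim_{\FF_2}\Sel_2(E) - \dim_{\FF_2}E(\QQ)[2] - c(E) $$
is even and non-negative, and $(-1)^{c(E)} = \varepsilon(E)$.
\end{thm}

\begin{thm}[The $2$-converse theorem {\cite[Theorem 1.1]{OA26a}}]\label{t:converse}
If $c(E) \in \{0,1\}$, then $E(\QQ)$ has rank $c(E)$ and the Tate--Shafarevich group of $E$ is finite.
\end{thm}

Our curves have rational $2$-torsion, and for these Theorem~\ref{t:converse} is also the main result of~\cite{OA26b}. For a parameter $u$ over $\QQ$ we identify $\Sel_2(E_u)$ with the group of those $\beta \in H(\QQ)$ which lie in $W_v(u)$ for every place $v$.

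\begin{define}\label{d:admissible}
Let $\alpha = (m_1,m_2,m_3) \in H_T$. A parameter $u$ over $\QQ$ is \textbf{$T$-admissible} for $\alpha$ if the following conditions hold.
\begin{enumerate}[(1)]
\item
There are distinct primes $p_1,p_2,p_3 \notin T$ such that $u_r \in p_r\ZZ_T^*$ for each $r$.
\item
The partial Selmer group $\Sel((u)_{v \in T})$ is generated by $\alpha$.
\item
For each $r$, the class $m_r$ is a square in $\QQ_{p_r}$.
\end{enumerate}
We allow $\alpha$ to be trivial.
\end{define}

These conditions say nothing about the Legendre symbols of the $p_r$ with one another, and the Selmer group of $E_u$ may depend on these symbols. One quadratic twist removes this ambiguity.

\begin{prop}\label{p:twist}
Let $u$ be $T$-admissible for $\alpha$. Let $q \notin T \cup \{p_1,p_2,p_3\}$ be a prime which is a square in $\QQ_v$ for every $v \in T$ and satisfies
\begin{equation}\label{e:symbols}
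\leg{q}{p_1} = \leg{q}{p_2} = -1, \qquad \leg{q}{p_3} = -\varepsilon(E_u).
\end{equation}
Then $\Sel_2(E_{qu})$ contains $\alpha$ and has dimension $3$, and $c(E_{qu}) = 1$.
\end{prop}
\begin{proof}
Write $\Sigma = \Sel_2(E_{qu})$. We have $q \equiv 1 \pmod 8$. By quadratic reciprocity, every $T$-unit is a square in $\QQ_q$ and $\leg{p_r}{q} = \leg{q}{p_r}$. In particular, all of $H_T$ becomes trivial in $H(\QQ_q)$. The parameter $qu$ falls under case (2) of Lemma~\ref{l:types} at each $p_r$, under case (3) at $q$, and under case (1) at the other primes outside $T$. For $v \in T$ we have $W_v(qu) = W_v(u)$ by Lemma~\ref{l:local}(1).

We first check that $\alpha \in \Sigma$. The local condition holds at the places of $T$ by Definition~\ref{d:admissible}(2), and at $p_r$ by Definition~\ref{d:admissible}(3) and Lemma~\ref{l:types}(2). It holds at $q$ because $\alpha$ is trivial there, and at the remaining primes by Lemma~\ref{l:types}(1).

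Next we show that $\dim\Sigma \leq 4$. Let $\Sigma_0$ be the kernel of the localization map $\Sigma \to W_q(qu)$. The target has dimension $2$, so it is enough to show that $\dim\Sigma_0 \leq 2$. Put
$$ \pi_1 = (1,p_1,p_1), \qquad \pi_2 = (p_2,1,p_2), \qquad \pi_3 = (p_3,p_3,1). $$
An element $\beta \in \Sigma_0$ has even valuations outside $T \cup \{p_1,p_2,p_3\}$, and $\beta_r$ has even valuation at $p_r$. It can hence be written uniquely as
$$ \beta = \gamma\,\pi_1^{n_1}\pi_2^{n_2}\pi_3^{n_3}, \qquad \gamma \in H_T, \quad n_r \in \ZZ/2. $$
Suppose that $\beta$ lies in the kernel of the homomorphism $n_3: \Sigma_0 \to \ZZ/2$. Both $\beta$ and $\gamma$ are trivial at $q$, so $p_1^{n_1}$ and $p_2^{n_2}$ are squares in $\QQ_q$. By~\eqref{e:symbols} this forces $n_1 = n_2 = 0$. Then $\beta$ belongs to $H_T$ and satisfies the local conditions at $T$, so $\beta \in \{1,\alpha\}$. It follows that $\dim\Sigma_0 \leq 2$.

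Finally we compute the root number. By Lemma~\ref{l:types} the conductor $N$ of $E_u$ is the product of $p_1p_2p_3$ and a $T$-unit. Since $q$ is a fundamental discriminant prime to $N$, the usual formula for the root number of a quadratic twist gives
$$ \varepsilon(E_{qu}) = \varepsilon(E_u)\leg{-N}{q} = \varepsilon(E_u)\leg{q}{p_1}\leg{q}{p_2}\leg{q}{p_3} = -1. $$
By Theorem~\ref{t:parity}, $c(E_{qu})$ is odd and $\dim\Sigma - 2 - c(E_{qu})$ is even and non-negative. As $\dim\Sigma \leq 4$, we must have $c(E_{qu}) = 1$ and $\dim\Sigma = 3$.
\end{proof}

\begin{cor}\label{c:soluble}
In the situation of Proposition~\ref{p:twist}, the group $E_{qu}(\QQ)$ has rank $1$ and $\alpha \in \delta(E_{qu}(\QQ))$.
\end{cor}
\begin{proof}
The rank is $1$ by Theorem~\ref{t:converse}. Hence $\delta(E_{qu}(\QQ))$ has dimension $3$, and so it is the whole Selmer group.
\end{proof}

\section{Common values of pairs of diagonal ternary forms}\label{s:main}

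Let $k \geq 1$. For $j = 1,\dots,k$ and $r = 1,2,3$ let $c_{j,r} \in \QQ^2$, and assume that these $3k$ vectors are pairwise linearly independent. We consider the quadratic maps
$$ \varphi_j(x_1,x_2,x_3) = x_1^2c_{j,1} + x_2^2c_{j,2} + x_3^2c_{j,3}. $$
A \textbf{common value} over a field $K \supseteq \QQ$ is an element of $\bigcap_j \varphi_j(K^3) \subseteq K^2$. We write $m_{j,r}$ and $u_{j,r}$ for the constants and linear forms attached to $\varphi_j$ in~\eqref{e:data}. We also set $\alpha_j = (m_{j,1},m_{j,2},m_{j,3})$ and $u_j = (u_{j,1},u_{j,2},u_{j,3})$.

\subsection{Main results}

\begin{thm}\label{t:main}
Assume that $\varphi_1,\dots,\varphi_k$ have a non-zero common value over $\QQ_v$ for every place $v$. Then they have a non-zero common value $w$ over $\QQ$. Moreover, $w$ can be chosen so that each $E_{u_j(w)}$ is an elliptic curve of rank $1$.
\end{thm}

The system $\varphi_1 = \dots = \varphi_k$ consists of $2k-2$ quadrics in $3k$ variables. The case $k=2$ is the one announced in the introduction.

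\begin{proof}[Proof of Theorem~\ref{t:intro} assuming Theorem~\ref{t:main}]
Take $c_{1,r} = (a_r,b_r)$ and $c_{2,r} = -(a_{r+3},b_{r+3})$ for $r = 1,2,3$. Then~\eqref{e:main} reads
$$ \varphi_1(x_1,x_2,x_3) = \varphi_2(x_4,x_5,x_6), $$
and a non-zero common value over $\QQ$ gives a non-zero rational solution. It remains to find a non-zero common value over each $\QQ_v$.

Consider a non-zero solution over $\QQ_v$. If its common value is non-zero we are done. Otherwise one of the two maps, say $\varphi_1$, has a zero $x \neq 0$ in $\QQ_v^3$. The vectors $c_{1,r}$ are pairwise independent, so no coordinate of $x$ vanishes, and $\varphi_1$ is a submersion at $x$. The set $\varphi_1(\QQ_v^3)$ therefore contains a neighborhood of $0$. Being stable under multiplication by squares, it is all of $\QQ_v^2$. Any non-zero value of $\varphi_2$ is then a common value.
\end{proof}

We now turn to the proof of Theorem~\ref{t:main}.

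\subsection{An outline of the proof}

\begin{enumerate}[(1)]
\item
We start with local common values at a finite set of places containing all the bad primes. They determine $k$ partial Selmer groups, the $j$-th of which contains $\alpha_j$.
\item
In \S\ref{ss:suitable} we add primes one at a time. Each new prime divides just one of the $3k$ linear forms, so it shrinks one partial Selmer group and leaves the others unchanged. We continue until the $j$-th group is generated by $\alpha_j$ for every $j$. This needs no assumption on the coefficients.
\item
In \S\ref{ss:fibration} we approximate the local values by a rational vector $w$ at which each linear form is, up to a unit, a prime. Reciprocity shows that all the parameters $u_j(w)$ are admissible.
\item
In \S\ref{ss:proof} we multiply $w$ by a prime $q$. The conditions~\eqref{e:symbols} for different $j$ concern different primes, so a single $q$ satisfies all of them.
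\end{enumerate}

\subsection{Prime values of linear forms}

We will use the theorem of Green, Tao and Ziegler on linear equations in primes~\cite{GT10,GT12,GTZ12} through the following consequence, due to Harpaz, Skorobogatov and Wittenberg.

\begin{thm}[{\cite[Proposition 1.2]{HSW14}}]\label{t:gtz}
Let $T$ be a finite set of places containing $\infty$, let $\theta_1,\dots,\theta_n \in \ZZ_T$ be distinct, and let $C > 0$. Let $(\lambda_p,\mu_p) \in \QQ_p^2$ be given for each prime $p \in T$. Then there exists $(\lambda,\mu) \in \ZZ_T^2$ such that
\begin{enumerate}[(1)]
\item
$\lambda > C\mu > 0$;
\item
$(\lambda,\mu)$ is as close as we wish to $(\lambda_p,\mu_p)$ for each prime $p \in T$;
\item
$\lambda - \theta_i\mu \in p_i\ZZ_T^*$ for $i = 1,\dots,n$, where $p_1,\dots,p_n$ are distinct primes outside $T$.
\end{enumerate}
\end{thm}

\subsection{Suitable adelic points}\label{ss:suitable}

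From now on we assume the hypothesis of Theorem~\ref{t:main}. For a place $v$, let $U_v \subseteq \QQ_v^2$ be the set of common values at which none of the $u_{j,r}$ vanishes.

\begin{lem}\label{l:open}
The set $U_v$ is open and non-empty.
\end{lem}
\begin{proof}
By Lemma~\ref{l:values} and Lemma~\ref{l:local}(1), the values of $\varphi_j$ at which $u_{j,1}u_{j,2}u_{j,3} \neq 0$ form an open set. Hence $U_v$ is open.

Let $w$ be a non-zero common value. The linear forms are pairwise non-proportional, so at most one of them vanishes at $w$. Suppose that $u_{j,r}(w) = 0$, and write $w = \varphi_j(x)$. By the first paragraph, $w$ is an interior point of $\varphi_{j'}(\QQ_v^3)$ for every $j' \neq j$. By~\eqref{e:covering} the polynomial $u_{j,r} \circ \varphi_j$ is not identically zero. For $x'$ close to $x$ and not a zero of this polynomial, we have $\varphi_j(x') \in U_v$.
\end{proof}

In particular $U_\infty$ contains a rational vector. The statement of Theorem~\ref{t:main} is unaffected if we apply one element of $\mathrm{GL}_2(\QQ)$ to all the $c_{j,r}$, since this multiplies each $u_j(w)$ by a square. We may therefore assume that $(1,0) \in U_\infty$. We can then write
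$$ u_{j,r}(\lambda,\mu) = \kappa_{j,r}(\lambda - \theta_{j,r}\mu), $$
where $\kappa_{j,r} \in \QQ^*$ and the $3k$ rational numbers $\theta_{j,r}$ are distinct.

We fix a finite set of places $S$ containing $\infty$, $2$ and $3$. We take it so large that the $\theta_{j,r}$ are $S$-integers, and that the $m_{j,r}$, the $\kappa_{j,r}$ and the non-zero differences of the $\theta_{j,r}$ are $S$-units.

\begin{define}
Let $T \supseteq S$ be a finite set of places. A \textbf{partial adelic point} over $T$ is a family $\ww = (w_v)_{v \in T}$ with $w_v \in U_v$ and $w_\infty = (1,0)$. We set
$$ \Sel_j(\ww) = \Sel\big((u_j(w_v))_{v \in T}\big). $$
This group contains $\alpha_j$ by Lemma~\ref{l:values}. We say that $\ww$ is \textbf{suitable} if $\Sel_j(\ww)$ is generated by $\alpha_j$ for every $j$.
\end{define}

\begin{prop}\label{p:suitable}
There exists a suitable partial adelic point over some $T \supseteq S$.
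\end{prop}
\begin{proof}
Partial adelic points exist by Lemma~\ref{l:open}. Choose $T$ and $\ww$ so that $\sum_j \dim\Sel_j(\ww)$ is minimal, and suppose that some $\Sel_j(\ww)$ contains an element $\beta \notin \{1,\alpha_j\}$.

We claim that $\beta_r \notin \{1,m_{j,r}\}$ in $\QQ^*/\QQ^{*2}$ for some $r$. If not, we can write $\beta_r = m_{j,r}^{n_r}$ with $n_r \in \{0,1\}$ for each $r$. Two of the three exponents are equal, say to $n$. Then $\beta$ and $\alpha_j^n$ agree in two coordinates, and hence also in the third. This contradicts the choice of $\beta$.

Fix such an $r$. By Chebotarev's theorem there is a prime $p \notin T$ at which $m_{j,r}$ is a square and $\beta_r$ is not. Put $w_p = (\theta_{j,r}+p,1)$. By the choice of $S$, the element $u_{j,r}(w_p)$ has valuation $1$, and the other $3k-1$ linear forms take unit values at $w_p$. By Lemma~\ref{l:types} we have $\alpha_{j'} \in W_p(u_{j'}(w_p))$ for every $j'$. Here we use case (1) when $j' \neq j$, and case (2) when $j' = j$. Thus $w_p \in U_p$ by Lemma~\ref{l:values}.

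Adjoining $w_p$ to $\ww$ gives a partial adelic point $\ww'$ over $T \cup \{p\}$. Proposition~\ref{p:compare} shows that $\Sel_{j'}(\ww') = \Sel_{j'}(\ww)$ for $j' \neq j$ and that $\Sel_j(\ww') \subsetneq \Sel_j(\ww)$. This contradicts minimality.
\end{proof}

\subsection{Admissible fibers}\label{ss:fibration}

\begin{prop}\label{p:fibration}
Let $\ww$ be a suitable partial adelic point over $T$. Then there exists $w \in \ZZ_T^2$ such that $u_j(w)$ is $T$-admissible for $\alpha_j$ for every $j$, and such that the $3k$ associated primes $p_{j,r}$ are distinct.
\end{prop}
\begin{proof}
Apply Theorem~\ref{t:gtz} to the $\theta_{j,r}$ and the local vectors $w_p$, with $C > \max|\theta_{j,r}|$. We obtain $w = (\lambda,\mu)$ with $u_{j,r}(w) \in p_{j,r}\ZZ_T^*$ for distinct primes $p_{j,r} \notin T$. This is Condition (1) of Definition~\ref{d:admissible}.

Since $\lambda - \theta_{j,r}\mu > 0$, the sign of $u_{j,r}(w)$ is that of $u_{j,r}(w_\infty)$. If $w$ is close enough to $w_p$ at the primes of $T$, Lemma~\ref{l:local}(1) gives
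$$ W_v(u_j(w)) = W_v(u_j(w_v)) \qquad \text{for all } v \in T \text{ and all } j. $$
As $\ww$ is suitable, Condition (2) follows.

To prove Condition (3) we fix $j$ and drop it from the notation. For $v \in T$ we have $\alpha \in W_v(u(w))$, so $w = \varphi(x)$ for some $x \in \QQ_v^3$ by Lemma~\ref{l:values}. From~\eqref{e:covering} and the identity $m_{r+1}m_{r+2} = m_r\Delta_r^2$ we get
$$ m_{r+1}u_r(w) = (m_{r+1}x_{r+1})^2 - m_r(\Delta_rx_{r+2})^2. $$
Hence the symbol $(m_r,m_{r+1}u_r(w))_v$ vanishes for $v \in T$. It also vanishes for $v \notin T \cup \{p_r\}$, where both entries are units. By Hilbert reciprocity it vanishes at $p_r$. At this prime the first entry is a unit and the second has valuation $1$, so $m_r$ is a square in $\QQ_{p_r}$.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Choose $T$ and $\ww$ by Proposition~\ref{p:suitable}, and then $w$ by Proposition~\ref{p:fibration}. The primes $p_{j,r}$ are distinct and lie outside $T$. By Dirichlet's theorem there is thus a prime $q$ which is congruent to $1$ modulo $8$ and modulo every odd prime of $T$, and which satisfies
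$$ \leg{q}{p_{j,1}} = \leg{q}{p_{j,2}} = -1, \qquad \leg{q}{p_{j,3}} = -\varepsilon(E_{u_j(w)}) \qquad (j = 1,\dots,k). $$
This prime is a square at every place of $T$. The hypotheses of Proposition~\ref{p:twist} therefore hold for each $u_j(w)$, with the same $q$.

We have $qu_j(w) = u_j(qw)$. By Corollary~\ref{c:soluble}, the group $E_{u_j(qw)}(\QQ)$ has rank $1$ and its image under $\delta$ contains $\alpha_j$. Lemma~\ref{l:values} now shows that $qw \in \varphi_j(\QQ^3)$ for every $j$. Hence $qw$ is the required common value.
\end{proof}

\subsection{Five variables}\label{ss:five}

We finish by showing that Theorem~\ref{t:intro} is sharp.

\begin{prop}
The system~\eqref{e:example} defines a smooth surface which has points over every completion of $\QQ$ and no point over $\QQ$.
\end{prop}
\begin{proof}
The $2 \times 2$ minors of the coefficient matrix are non-zero and are divisible only by the primes $2$, $3$, $17$ and $409$. So the surface is smooth and has smooth reduction at every other prime. At such a prime it has a point by the Chevalley--Warning theorem and Hensel's lemma. With $f = 2(s+t)$ and $g = (s-t)/2$ the system becomes
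$$ fg = x^2 - 409y^2, \qquad (f+2g)(f+8g) = x^2 - 409z^2. $$
In $\RR$, $\QQ_2$, $\QQ_3$ and $\QQ_{17}$ the number $409$ is a square, and there is a point with $f=g=0$. Over $\QQ_{409}$ we have the point $(f,g,x,y,z) = (36,1,6,0,\sqrt{-4})$.

Suppose that there is a rational point. Then $(f,g) \neq (0,0)$, and we may take $f$ and $g$ to be coprime integers. If $fg = 0$, then $x=y=0$ and $-409z^2 \in \{1,16\}$. If $(f+2g)(f+8g) = 0$, then $x=z=0$ and $409y^2 \in \{2,8\}$. Both cases are impossible, so the two products are non-zero norms from $\QQ(\sqrt{409})$.

The primes $2$ and $3$ split in this field, and $\gcd(f+2g,f+8g)$ divides $6$. Hence $g$ and $f+2g$ have even valuation at every inert prime. By quadratic reciprocity, $-1$ and all split primes are squares modulo $409$. It follows that $g$ and $f+2g$ are squares modulo $409$.

On the other hand $x$, $y$ and $z$ are integral at $409$, so that $fg \equiv (f+2g)(f+8g)$ modulo $409$. This congruence reads $(f-36g)(f+45g) \equiv 0$. Thus $g \not\equiv 0$, and $f+2g$ is congruent to $38g$ or to $-43g$. Neither $38$ nor $-43$ is a square modulo $409$, which is a contradiction.
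\end{proof}

\begin{thebibliography}{CTSSD98}

\bibitem[BSD75]{BSD75} B.~J. Birch and H.~P.~F. Swinnerton-Dyer, The Hasse problem for rational surfaces, \emph{J. reine angew. Math.} 274/275 (1975), 164--174.

\bibitem[BMS14]{BMS14} T.~D. Browning, L. Matthiesen and A.~N. Skorobogatov, Rational points on pencils of conics and quadrics with many degenerate fibers, \emph{Ann. of Math.} 180 (2014), 381--402.

\bibitem[Ca62]{Ca62} J.~W.~S. Cassels, Arithmetic on curves of genus 1, IV. Proof of the Hauptvermutung, \emph{J. reine angew. Math.} 211 (1962), 95--112.

\bibitem[CTSS87]{CTSS87} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and P. Swinnerton-Dyer, Intersections of two quadrics and Ch\^atelet surfaces, I and II, \emph{J. reine angew. Math.} 373 (1987), 37--107, and 374 (1987), 72--168.

\bibitem[CTS26]{CTS26} J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, Hasse principles from BSD for small Selmer corank, arXiv:2612.02859.

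\bibitem[CTSSD98]{CTSSD98} J.-L. Colliot-Th\'el\`ene, A.~N. Skorobogatov and P. Swinnerton-Dyer, Hasse principle for pencils of curves of genus one whose Jacobians have rational 2-division points, \emph{Invent. Math.} 134 (1998), 579--650.

\bibitem[Co71]{Co71} R.~J. Cook, Simultaneous quadratic equations, \emph{J. London Math. Soc.} (2) 4 (1971), 319--326.

\bibitem[GT10]{GT10} B. Green and T. Tao, Linear equations in primes, \emph{Ann. of Math.} 171 (2010), 1753--1850.

\bibitem[GT12]{GT12} B. Green and T. Tao, The M\"obius function is strongly orthogonal to nilsequences, \emph{Ann. of Math.} 175 (2012), 541--566.

\bibitem[GTZ12]{GTZ12} B. Green, T. Tao and T. Ziegler, An inverse theorem for the Gowers $U^{s+1}[N]$-norm, \emph{Ann. of Math.} 176 (2012), 1231--1372.

\bibitem[Ha19]{Ha19} Y. Harpaz, Integral points on conic log K3 surfaces, \emph{J. Eur. Math. Soc.} 21 (2019), 627--664.

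\bibitem[HS16]{HS16} Y. Harpaz and A.~N. Skorobogatov, Hasse principle for Kummer varieties, \emph{Algebra Number Theory} 10 (2016), 813--841.

\bibitem[HSW14]{HSW14} Y. Harpaz, A.~N. Skorobogatov and O. Wittenberg, The Hardy--Littlewood conjecture and rational points, \emph{Compos. Math.} 150 (2014), 2095--2111.

\bibitem[HB18]{HB18} D.~R. Heath-Brown, Zeros of pairs of quadratic forms, \emph{J. reine angew. Math.} 739 (2018), 41--80.

\bibitem[KP24]{KP24} P. Koymans and C. Pagano, Hilbert's tenth problem via additive combinatorics, arXiv:2412.01768.

\bibitem[MR10]{MR10} B. Mazur and K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, \emph{Invent. Math.} 181 (2010), 541--575.

\bibitem[Mo96]{Mo96} P. Monsky, Generalizing the Birch--Stephens theorem. I. Modular curves, \emph{Math. Z.} 221 (1996), 415--420.

\bibitem[MS24]{MS24} A. Morgan and A.~N. Skorobogatov, Hasse principle for intersections of two quadrics via Kummer surfaces, arXiv:2407.16459.

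\bibitem[OA26a]{OA26a} OpenAI, Goldfeld's analytic density conjecture and the 2-converse for elliptic curves, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[OA26b]{OA26b} OpenAI, A pointwise 2-converse for elliptic curves with rational two-torsion, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[Sil09]{Sil09} J.~H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Graduate Texts in Mathematics 106, Springer, 2009.

\bibitem[SSD05]{SSD05} A.~N. Skorobogatov and P. Swinnerton-Dyer, 2-descent on elliptic curves and rational points on certain Kummer surfaces, \emph{Adv. Math.} 198 (2005), 448--483.

\bibitem[SD95]{SD95} P. Swinnerton-Dyer, Rational points on certain intersections of two quadrics, in \emph{Abelian varieties (Egloffstein, 1993)}, de Gruyter, 1995, 273--292.

\bibitem[SD01]{SD01} P. Swinnerton-Dyer, The solubility of diagonal cubic surfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 34 (2001), 891--912.

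\bibitem[Wei26]{Wei26} D. Wei, Intersections of two quadrics in $\mathbf{P}^5$ and $\mathbf{P}^6$, arXiv:2612.12782.

\bibitem[Wit07]{Wit07} O. Wittenberg, \emph{Intersections de deux quadriques et pinceaux de courbes de genre 1}, Lecture Notes in Mathematics 1901, Springer, 2007.

\end{thebibliography}

\end{document}
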